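\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\h{\mathfrak{h}}
\def\OO{\mathcal{O}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\newcommand{\bs}{\backslash}

\begin{document}

\title[A theta kernel for the quintic cover]{Theta Kernels and the Shimura Lift:\\ the quintic covering of $\SL_2$}
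\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an integral kernel for the Shimura correspondence between the $5$-fold covering of $\SL_2$ and $\SL_2$, over any number field containing the fifth roots of unity. Such kernels were found in degree $2$ by Shintani and Niwa, and in degree $3$ by Ginzburg, Rallis and Soudry. Ours is a Fourier coefficient of the exceptional representation of the $5$-fold covering of $E_8$. The lift of every genuine cuspidal representation is nonzero, cuspidal and functorial, and its $a$-th Whittaker coefficient unfolds to the $a^5$-th coefficient of the original form. We deduce that the image of the correspondence is characterized by a period, and express products of Fourier coefficients of quintic cusp forms through this period.
\end{abstract}

\maketitle

\section*{Introduction}
Shimura \cite{Shi73} attached to a cusp form of half-integral weight a form of integral weight, built from the Fourier coefficients of the first form at square indices. His proof used the Converse Theorem. Soon afterwards Shintani \cite{Shn75} and Niwa \cite{Niw75} showed that the lift and its adjoint are integral operators with a theta series as their kernel. Much of what is known about Fourier coefficients in half-integral weight comes from this kernel, including the theorems of Waldspurger \cite{Wal80} and of Kohnen and Zagier \cite{KZ81,Koh85}.

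For coverings of $\GL_2$ of any degree $m$, Flicker \cite{Fli80} established the correspondence by the trace formula. The doubling integrals of Kaplan \cite{Kap19} for $\Sp_{2n}^{(m)}$ were developed with a lift via the Converse Theorem in view; see also \cite{Liu26} for $n=1$. Both methods compare Hecke eigenvalues. When $m>2$ local Whittaker models are not unique, and the Hecke relations leave most Fourier coefficients undetermined. To relate these coefficients to the linear group one wants a kernel.

In this work we construct a kernel for $m=5$. The construction is exceptional. It applies to $\SL_2$ and to this degree, and it does not solve the lifting problem of \cite{Kap19} for general $n$ and $m$. The existence of an abstract correspondence in rank one is due to Flicker, although we do not use his theorem. The new results are the kernel, the period criterion and the identity for Fourier coefficients.

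\subsection{The quadratic and cubic cases}
For $m=2$ the kernel is the Weil representation of $\Sp_6^{(2)}$, restricted to $\SL_2^{(2)}\times\SO_3$. For $m=3$, Ginzburg, Rallis and Soudry \cite{GRS97} restricted the minimal representation of the cubic cover of $G_2$ to a product of two copies of $\SL_2$. They also characterized the image of the cubic lift by a period, and Mao and Rallis \cite{MR99} obtained the corresponding relative trace identity.

In both cases the ambient cover splits over exactly one member of a commuting pair, and the representation being restricted is attached to a nilpotent orbit of dimension $6$. The theta lifts of Leslie \cite{Les19} and of Friedberg and Ginzburg \cite{FG20} involve higher degrees, but in those degrees they relate two nonlinear groups. We are not aware of an earlier kernel between $\SL_2^{(5)}$ and $\SL_2$.

\subsection{A kernel for the quintic cover}
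Let $F$ be a number field containing $\mu_5$, let $G=\SL_2$, and let $H$ be the split group of type $E_8$. The exceptional representation $\Theta$ of $H^{(5)}(\A)$ is far from minimal: it is attached to the orbit $A_4+A_3$, of dimension $200$. We cut it down by a Fourier coefficient along the orbit $A_4+A_2$, of dimension $194$. The stabilizer of this coefficient contains two commuting copies of $G$, of Dynkin indices $1$ and $15$. Each $\theta\in\Theta$ therefore gives an automorphic function $K_\theta$ on $G^{(5)}(\A)\times G(\A)$.

For cusp forms $\varphi$ on $G^{(5)}(\A)$ (genuine) and $\phi$ on $G(\A)$ put
\begin{align}\label{eq:lifts}
\theta(\varphi)(g')=\int\limits_{G(F)\bs G(\A)}K_\theta(g,g')\overline{\varphi(g)}\,dg,\qquad
\theta(\phi)(g)=\int\limits_{G(F)\bs G(\A)}K_\theta(g,g')\overline{\phi(g')}\,dg'.
\end{align}
The dual group is $\SO_3(\C)$ on both sides. We say that $\sigma$ is a Shimura lift of $\pi$ if their Satake parameters agree at almost all places. Let $W_a$ denote the Whittaker coefficient with respect to $b\mapsto\psi(ab)$.

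\begin{theorem*}[Theorem~\ref{thm:lift}]
Let $\pi$ be a genuine irreducible cuspidal representation of $G^{(5)}(\A)$. The functions $\theta(\varphi)$, $\varphi\in\pi$, span a nonzero cuspidal representation of $G(\A)$, all of whose irreducible summands are Shimura lifts of $\pi$. The coefficient $W_a$ is nonzero on it if and only if $W_{a^5}$ is nonzero on $\pi$.
\end{theorem*}

For $l\in F^*$, the $l$-th Whittaker coefficient of $K_\theta$ in its first variable is an automorphic function on the linear group. Let $P_l(\theta,\phi)$ be its integral against $\overline{\phi}$. This period takes the place of the toric period in the work of Waldspurger.

\begin{theorem*}[Theorem~\ref{thm:back}]
The functions $\theta(\phi)$ are cuspidal and span a dense subspace of the genuine cuspidal spectrum. An irreducible cuspidal representation of $G(\A)$ is a Shimura lift of a genuine cuspidal representation if and only if one of the periods $P_l$ is nonzero on it.
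\end{theorem*}

Our last result is a quintic version of the formula of Kohnen \cite{Koh85} for a product of two Fourier coefficients. The sums are over orthonormal bases of corresponding near equivalence classes; see \S~\ref{sec:periods} for the precise statement.

\begin{theorem*}[Theorem~\ref{thm:KZ}]
For a large finite set of places $S$ and any genuine test function $\Phi$ on $G^{(5)}(F_S)$, there is $\theta\in\Theta$ such that for all $l\in F^*$ and all classes,
\begin{align*}
\sum_{\varphi}W_l(\varphi)(1)\int\limits_{G(F_S)}\Phi(g)\overline{W_1(\varphi)(g)}\,dg=\sum_{\phi}P_l(\theta,\phi)\,W_1(\phi)(1).
\end{align*}
\end{theorem*}

\subsection{Further background}
Exceptional representations were introduced by Kubota and by Kazhdan and Patterson \cite{KP84}. We use two local results about them: the computation of their wave front sets by Karasiewicz, Okada and Wang \cite{KOW24}, and the count of their Whittaker functionals by Gao \cite{Gao17}.

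Applying a Fourier coefficient before restricting to a commuting pair is the device of \cite{Kap19,FG20}. Our unfolding uses root exchange \cite{GRS11}, organized along a path of semisimple elements as in Gomez, Gourevitch and Sahi \cite{GGS17,GGS21}. The choice of the two orbits was suggested by the unusual singularity which Fu, Juteau, Levy and Sommers \cite{FJLS17} found in the closure of $A_4+A_3$ (see also \cite{BBF23}). Their description of that singularity is not needed in the proofs.

\subsection{Description of the contents by section}
Section~\ref{sec:prelim} contains the embedding, the properties of $\Theta$ and the root exchange. In Section~\ref{sec:slice} we determine which characters can occur in the Fourier expansions; the exponent $5$ appears in Lemma~\ref{lem:curve}. The global theorems are proved in Section~\ref{sec:global}, and the matching of Satake parameters in Section~\ref{sec:local}.

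\section{Preliminaries}\label{sec:prelim}
\subsection{The groups}
Fix a nontrivial character $\psi$ of $F\bs\A$. For an $F$-group $X$ write $[X]=X(F)\bs X(\A)$; this quotient has measure $1$ when $X$ is unipotent. In $G=\SL_2$ put $n(b)=\left(\begin{smallmatrix}1&b\\&1\end{smallmatrix}\right)$.

Let $T$ be a split maximal torus of $H$, with cocharacter lattice $Y$, and let $\h$ be the Lie algebra of $H$. The simple roots are numbered as in Bourbaki: $\alpha_1,\alpha_3,\alpha_4,\ldots,\alpha_8$ form a chain and $\alpha_2$ is joined to $\alpha_4$. Let $\omega_1,\ldots,\omega_8$ be the dual basis of $Y$, and fix root vectors $X_\alpha$. Normalize the invariant form on $\h$ so that coroots have norm $2$. Then
\begin{align*}
(\omega_5,\omega_5)=20,\qquad(\omega_5,\omega_8)=5,\qquad(\omega_8,\omega_8)=2,
\end{align*}
and $\omega_8$ is the coroot of the highest root $\beta$.

The centralizer of $x$ in $\h$ is denoted $\mathfrak z(x)$. All the semisimple elements $s$ that we use are split with rational eigenvalues, which we call $s$-weights. For an $s$-stable subspace $\mathfrak a$, the notation $\mathfrak a^s_2$, $\mathfrak a^s_{>1}$, etc.\ stands for the corresponding sums of eigenspaces.

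\subsection{Covering groups}
Let $G^{(5)}$ and $H^{(5)}$ be the $5$-fold coverings of Matsumoto, local or adelic. In the framework of \cite{BD} they correspond to the quadratic form $Q$ which is $1$ on coroots. Preimages of subgroups are marked with a tilde, and ``genuine'' refers to a fixed faithful character of $\mu_5$. The coverings split uniquely over rational points and over unipotent subgroups, and these splittings are compatible with each other and with conjugation \cite[Appendix~I]{MW95}. We omit them from the notation.

For $t\in T$ let $t^{[5]}$ be the fifth power of any preimage of $t$. The map $t\mapsto t^{[5]}$ is a Weyl equivariant homomorphism which is trivial on elements of order $5$. Since $Y$ is unimodular, the center of $\widetilde T$ is $\mu_5\times T^{[5]}$. The same description holds for the diagonal torus of $G$, because $5$ is odd.

\subsection{Embedding $G\times G$ in $H$}\label{sec:embedding}
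Put
\begin{align*}
f=\sum_{i\ne5,8}X_{-\alpha_i},\qquad X=X_{-\alpha_8},\qquad f'=f+X.
\end{align*}
These are regular nilpotent elements of standard Levi subgroups $L<M$, of types $A_4+A_2$ and $A_4+A_3$. Complete them to the standard triples $(e,h,f)$ and $(e',h',f')$. Then
\begin{align*}
\alpha_5(h)=-8,\qquad\alpha_8(h)=-2,\qquad\alpha_5(h')=-9,
\end{align*}
and the remaining simple roots take the value $2$. In particular all $h$-weights are even. Note also that $X\in\mathfrak z(e)$. Let $\OO$ be the geometric orbit of $f'$.

As modules for the derived group $\SL_5\times\SL_4$ of $M$, the spaces of $\omega_5$-weight $1,\ldots,5$ are, up to duals,
\begin{align}\label{eq:Mgrading}
\mathbf{10}\otimes\mathbf4,\qquad\mathbf5\otimes\mathbf6,\qquad\mathbf5\otimes\mathbf4,\qquad\mathbf{10}\otimes\mathbf1,\qquad\mathbf1\otimes\mathbf4.
\end{align}
Separate the positive roots outside $L$ by their coefficients $i$ and $j$ at $\alpha_5$ and $\alpha_8$. This gives the following modules for $\SL_5\times\SL_3$:
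\begin{align}\label{eq:table}
\begin{array}{c|cccccc}
&i=0&1&2&3&4&5\\\hline
j=0&&\mathbf{10}\otimes\mathbf3&\mathbf5\otimes\mathbf3&\mathbf5\otimes\mathbf1&&\\
1&\mathbf1\otimes\mathbf3&\mathbf{10}\otimes\mathbf1&\mathbf5\otimes\mathbf3&\mathbf5\otimes\mathbf3&\mathbf{10}\otimes\mathbf1&\mathbf1\otimes\mathbf3\\
2&&&&&&\mathbf1\otimes\mathbf1
\end{array}
\end{align}

Let $[k]$ be the irreducible $\mathfrak{sl}_2$-module of highest weight $k$. Under $(e,h,f)$ we have $\mathbf5=[4]$, $\mathbf{10}=[6]\oplus[2]$ and $\mathbf3=[2]$. Thus $[0]$ occurs in \eqref{eq:table} exactly at $(i,j)=(1,0)$ and $(5,2)$, once in each. The centralizer of the triple contains the split center of $L$, so it is split of type $A_1\times A_1$. We obtain two commuting homomorphisms $G\to H$ over $F$.

Their images are the left copy $G_L$, generated by the root subgroups of $\pm\beta$, and the right copy $G_R$, which lies in the standard $E_7$. We choose their coroots to be
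\begin{align*}
y=-\omega_8,\qquad z=5\omega_8-2\omega_5.
\end{align*}
Let $N_L=\{n_L(b)=\exp(bE_L)\}$ and $N_R=\{n_R(b)=\exp(bE_R)\}$ be the images of $\{n(b)\}$, and let $N_L^-$ and $N_R^-$ be the opposite subgroups. Let $T_R$ be the image of $z$ and put $B_R=T_RN_R$. We will fix the scaling of $E_L$ after Lemma~\ref{lem:curve}.

The entry $(i,j)$ of \eqref{eq:table} has $(y,z)$-weight $(-j,5j-2i)$. In particular $X$ has weight $(1,-5)$. Counting weights gives the decomposition of $\h$ under $G_L$, $G_R$ and the triple, in this order:
\begin{align}\label{eq:decomp}
\h&=[2,0,0]\oplus[1,5,2]\oplus[1,1,4]\oplus[1,3,6]\oplus\mathfrak e_7,\\\nonumber
\mathfrak e_7&=[0,2,0]\oplus[0,0,2]\oplus[0,4,2]\oplus[0,2,4]\oplus[0,6,4]\oplus[0,4,6]\oplus[0,2,8].
\end{align}

We have $Q(y)=1$ and $Q(z)=15$. By \cite{BD}, the pullback of $H^{(5)}$ is $G^{(5)}$ on the left copy and is trivial on the right copy. The local groups and $G(F)$ are perfect. Hence the splitting over the right copy is unique and agrees with the splittings above, and the two copies commute in $H^{(5)}$.

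\subsection{Unramified representations}
Let $\nu$ be a finite place with uniformizer $\varpi$. For a quasi-character $\eta$ of $F_\nu^*$, let $I(\eta)$ be the normalized principal series of $G(F_\nu)$. If $\mu$ is a quasi-character which is trivial on $\mu_5$, there is a unique genuine irreducible representation of the covering torus on which $\diag(c,c^{-1})^{[5]}$ acts by $\mu(c)$. Let $\widetilde I(\mu)$ be the representation of $G^{(5)}(F_\nu)$ induced from it.

In general position $\widetilde I(\mu)$ is irreducible, and $\widetilde I(\mu)$, $\widetilde I(\mu')$ share a constituent only if $\mu'=\mu^{\pm1}$. For unramified $\mu$, the unramified constituents of $I(\mu)$ and $\widetilde I(\mu)$ both have Satake parameter $\diag(\mu(\varpi),1,\mu(\varpi)^{-1})$. This is the normalization of \cite{Kap19}.

\subsection{The exceptional representation}\label{sec:theta}
For $\lambda\in\Hom(Y,\C)$, take the genuine automorphic representation of $\widetilde T(\A)$ on which $t^{[5]}$ acts by $|t^5|^\lambda$, and form the Borel Eisenstein series. By the Gindikin--Karpelevich formula \cite{Gao18}, the summand of its constant term indexed by a Weyl element $u$ is
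\begin{align*}
\prod_{\alpha>0,\ u\alpha<0}\frac{\zeta^S(5\langle\lambda,\alpha^\vee\rangle)}{\zeta^S(5\langle\lambda,\alpha^\vee\rangle+1)}
\end{align*}
times the local intertwining operators at the places of $S$. These operators are holomorphic and nonzero at the dominant point $\rho/5$, where $\rho$ is half the sum of the positive roots. So the $8$-fold residue at $\rho/5$ is nonzero, and only the longest element contributes to its constant term.

The residues are square-integrable and realize the product of the local Langlands quotients $\Theta_\nu$ (cf.\ \cite[\S~II.1]{KP84}). Let $\Theta$ be the space of smooth vectors of this representation. It consists of functions of uniform moderate growth.

In local statements $\nu$ will always lie outside a suitable finite set. We need three properties of $\Theta_\nu$.
\begin{enumerate}[label=(E\arabic*),leftmargin=*]
\item\label{E1} The normalized Jacquet module of $\Theta_\nu$ along the Borel subgroup is irreducible, with exponent $-\rho/5$. Its Jacquet module along any parabolic subgroup is an irreducible exceptional representation of the Levi part. Indeed, for each simple $\alpha$ the long intertwining operator factors through the rank one operator of $\alpha$, whose image has a single exponent. Hence $u\rho/5$ can be an exponent of $\Theta_\nu$ only if $u\alpha<0$ for all simple $\alpha$ (cf.\ \cite[Theorem~I.2.9]{KP84}).
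\item\label{E2} The stable wave front set of $\Theta_\nu$ is $\OO$. This is \cite[Theorem~1.1]{KOW24}, with the orbit identified in the tables of \cite{GLT25}.
\item\label{E3} An unramified exceptional representation of $\widetilde M$ has a one-dimensional space of Whittaker functionals.
\end{enumerate}

To obtain \ref{E3} we apply \cite[Theorem~1.1]{Gao17}. The coroot lattice of $M$ is a direct summand of $Y$, so the two bounds of that theorem coincide. Both equal the number of free orbits of the Weyl group $S_5\times S_4$ on $Y/5Y$. An element lies in a free orbit if and only if no root of $M$ vanishes on it modulo $5$. There are $5\cdot(4\cdot3\cdot2\cdot1)\cdot(4\cdot3\cdot2)=5!\,4!$ such elements, hence exactly one free orbit.

\subsection{Fourier coefficients on unipotent orbits}\label{sec:paths}
Let $U=\exp\mathfrak u$ be a unipotent subgroup and let $p\in\h$ be orthogonal to $[\mathfrak u,\mathfrak u]$. Then $\psi_p(u)=\psi((p,\log u))$ is a character of $U$. Put
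\begin{align*}
\theta^{U,p}(g)=\int\limits_{[U]}\theta(ug)\psi_p^{-1}(u)\,du,
\end{align*}
and locally let $J(U,p)$ be the unnormalized Jacquet module of $\Theta_\nu$ with respect to $(U,\psi_p)$. For a group normalizing a subspace $\mathfrak a$, write $\delta_{\mathfrak a}=|\det\Ad|_{\mathfrak a}|$.

The following variant of the method of \cite{GGS17,GGS21} does all of our unfolding. A \emph{path} $(p,s,w)$ consists of commuting semisimple elements $s,w$ with $[s,p]=-2p$ and $[w,p]=0$, together with a decomposition $\h=\mathfrak j\oplus\mathfrak k$ which is stable under $s$ and $w$. We require the form $(p,[\cdot,\cdot])$ to be nondegenerate on $\mathfrak j$. For rational $t$ put
\begin{align*}
s_t=s+tw,\qquad\mathfrak u_t=\mathfrak j^{s_t}_{>1}\oplus\mathfrak k^{s_t}_{\ge2},\qquad\mathfrak u_t^{\pm}=\mathfrak u_{t\pm\epsilon},\qquad\mathfrak v_t=\mathfrak u_t^-+\mathfrak k^{s_t}_2,
\end{align*}
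where $\epsilon>0$ is small. We only use values of $t$ for which $w$ has no negative weight on $\mathfrak k^{s_t}_2$.

Let $\mathfrak y_t^+$ and $\mathfrak y_t^-$ be the parts of $\mathfrak j^{s_t}_1$ of positive and negative $w$-weight. Then
\begin{align*}
\mathfrak v_t=\mathfrak u_t\oplus\mathfrak y_t^-,\qquad\mathfrak u_t^+=\mathfrak u_t\oplus\mathfrak y_t^+.
\end{align*}
Considering weights, all of these are Lie algebras on which $p$ defines a character. Denote the groups by $U_t$, $U_t^\pm$ and $V_t$. Finally let $\mathfrak x_t$ be the part of $(\mathfrak j^\perp)^{s_t}_{-2}$ of negative $w$-weight. It is dual to $\mathfrak v_t/\mathfrak u_t^-$. For all but finitely many $t$ we have $\mathfrak x_t=\mathfrak y_t^\pm=0$.

\begin{lemma}\label{lem:exchange}
\begin{enumerate}[leftmargin=*]
\item\label{it:expand} We have $\theta^{U_t^-,p}=\sum_{x\in\mathfrak x_t(F)}\theta^{V_t,p+x}$. Locally, $J(U_t^-,p)$ is the space of compactly supported sections of a sheaf on $\mathfrak x_t$ with fibers $J(V_t,p+x)$.
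\item\label{it:exch} Let $R<H$ normalize $U_t$, $V_t$ and $U_t^+$, and fix $\psi_p$ on each of them. Then locally
\begin{align*}
J(V_t,p)\otimes\delta_{\mathfrak v_t}^{-1/2}\cong J(U_t^+,p)\otimes\delta_{\mathfrak u_t^+}^{-1/2}
\end{align*}
as $\widetilde R$-modules. If $R$ has no nontrivial algebraic characters, the functions $\theta^{V_t,p}$ and the functions $\theta^{U_t^+,p}$, $\theta\in\Theta$, restrict to the same space of functions on $\widetilde R(\A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The quotient $V_t/U_t^-$ is a vector group, and the characters of $V_t$ extending $\psi_p$ are the $\psi_{p+x}$. So \eqref{it:expand} is Fourier expansion; locally see \cite{BZ76}.

For \eqref{it:exch} put $C=U_t$, $B=V_t$ and $D=U_t^+$. The form $(p,[\cdot,\cdot])$ puts $B/C$ and $D/C$ in duality. Locally, the Stone--von Neumann Theorem identifies $J(C,p)$ with the Schwartz functions on $C\bs B$ with values in $J(D,p)$. Integration over $C\bs B$ gives an isomorphism $J(B,p)\to J(D,p)$, and its Jacobian under $R$ is the stated twist.

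Globally, expand $\theta^{C,p}$ along $D/C$ and collapse the sum with the integral over $B$. For $r\in\widetilde R(\A)$ this gives
\begin{align*}
\theta^{B,p}(r)=\int\limits_{\mathfrak y_t^-(\A)}\theta^{D,p}(r\exp Z)\,dZ.
\end{align*}
By \cite{DM78}, $\theta$ is a finite sum of convolutions $\xi*\theta_0$ with $\xi\in C_c^\infty(D(\A))$. For one such convolution the integrand is $\widehat\xi(Z)\theta_0^{D,p}(r\exp Z)$, where
\begin{align*}
\widehat\xi(Z)=\int\limits_{D(\A)}\xi(d)\psi_p(\exp(Z)d\exp(-Z))\,dd
\end{align*}
is a Schwartz--Bruhat function. Hence $\theta^{B,p}(r)=\theta_1^{D,p}(r)$, with $\theta_1=\int\widehat\xi(Z)\exp(Z)\cdot\theta_0\,dZ$ in $\Theta$. The opposite inclusion is symmetric.
\end{proof}

If $p$ belongs to a triple $(e_p,h_p,p)$ which is centralized by $w$ and $s-h_p$, we can take $\mathfrak j=[e_p,\h]$ and $\mathfrak k=\mathfrak z(p)$. Then $\mathfrak j^\perp=\mathfrak z(e_p)$. We call this the standard decomposition. When $s=h_p$ every $t\geq0$ is allowed, because the $h_p$-weights of $\mathfrak k$ are at most $0$.

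\begin{lemma}\label{lem:vanish}
Let $p\in\h^s_{-2}$ and $p\notin\overline\OO$. Then $J(\exp\h^s_{\ge2},p)=0$. If $s$ and $p$ are defined over $F$, the corresponding Fourier coefficient vanishes on $\Theta$.
\end{lemma}
\begin{proof}
The global assertion follows from the local one, for which we follow \cite{GGS21}. Choose a triple for $p$ centralized by $w=s-h_p$, and consider the path $(p,h_p,w)$ with the standard decomposition.

Suppose that the module is nonzero. Since $\h^s_{>1}/\h^s_{>2}$ is abelian, $J(\exp\h^s_{>1},p+p')\ne0$ for some $p'$ with $s$-weights in $(-2,-1)$. We have $\h=[\h,p]\oplus\mathfrak j^\perp$. Conjugating by $\exp\h^s_{>0}$, one weight at a time, we may therefore assume $p'\in\mathfrak j^\perp$. Then $J(U_1,p)\ne0$, and $J(V_1,p)\ne0$ by the Stone--von Neumann Theorem.

Now let $t$ decrease to $0$. Lemma~\ref{lem:exchange} shows $J(\exp\h^{h_p}_{\ge2},p)\ne0$. By the theorem of M{\oe}glin and Waldspurger \cite{MW87}, extended to coverings in \cite{Pat15}, such an element $p$ lies in the closure of the wave front set. This contradicts \ref{E2}.
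\end{proof}

Call $t$ \emph{inert} if $p+x\notin\overline\OO$ for every nonzero $x\in\mathfrak x_t$. By Lemma~\ref{lem:vanish}, only $x=0$ then contributes in Lemma~\ref{lem:exchange}\eqref{it:expand}. We write $(U,p)\sim_R(U',p)$ if both of the following hold:
\begin{itemize}[leftmargin=*]
\item the local modules are isomorphic over $\widetilde R$, up to a twist by a positive character;
\item the global coefficients restrict to the same space of functions on $\widetilde{R^1}(\A)$, where $R^1$ is the subgroup of $R$ generated by its unipotent subgroups.
\end{itemize}

\begin{corollary}\label{cor:inert}
Suppose that every $t\in(t_0,t_1)$ is inert, and that $R$ is as in Lemma~\ref{lem:exchange}\eqref{it:exch} for $t_0\le t<t_1$. Then $(V_{t_0},p)\sim_R(U_{t_1}^-,p)$. Locally, the module $J(U_t^+,p)\otimes\delta_{\mathfrak u_t^+\cap\mathfrak j}^{-1/2}$ does not depend on $t\in[t_0,t_1)$.\qed
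\end{corollary}

\subsection{Semi--Whittaker coefficients}
Put
\begin{align*}
s^+=h'+\omega_5=h-4y,\qquad s^-=h'-\omega_5=h+y+z,\qquad V^{\pm}=\exp\h^{s^\pm}_{\ge2}.
\end{align*}
All $s^\pm$-weights are even.

\begin{proposition}\label{prop:top}
The coefficients $\theta^{V^\pm,f'}$ do not vanish identically on $\Theta$. Locally $J(V^\pm,f')$ is one-dimensional, and $\omega_5(c)^{[5]}$ acts on it by a positive scalar.
\end{proposition}
\begin{proof}
Use the path $(f',h',\pm\omega_5)$ with the standard decomposition, so that $V_1=V^\pm$. The Slodowy slice $f'+\mathfrak z(e')$ meets $\overline\OO$ only in $f'$, hence every $t$ is inert. For large $t$ we have $U_t=N_MU_P$. Here $P=MU_P$ is a parabolic subgroup, and $\psi_{f'}$ is a generic character of the maximal unipotent subgroup $N_M$ of $M$. The local assertions follow from Corollary~\ref{cor:inert}, \ref{E1} and \ref{E3}.

Globally we must show that the space $\mathcal V$ of constant terms along $U_P$, restricted to $\widetilde M(\A)$, is generic. We adapt \cite[Theorem~II.2.5]{KP84}. The space $\mathcal V$ is nonzero, and at $\nu$ it is a sum of copies of a generic irreducible representation. Let $P'<M$ be the parabolic subgroup which meets $\SL_5$ and $\SL_4$ in the parabolic subgroups of types $(4,1)$ and $(3,1)$.

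The bottom piece of the Bernstein--Zelevinsky filtration at $\nu$ (\cite[\S~5]{BZ76}), taken in both factors, is a nonzero subspace of $\mathcal V$. It is stable under $\widetilde{P'}(\A)$, and all the degenerate coefficients in the column by column Fourier expansion vanish on it at the identity. Take a nonzero function in this subspace. By weak approximation $M(F)P'(\A)$ is dense in $M(\A)$, so the function is nonzero at some point of $\widetilde{P'}(\A)$. Its Fourier expansion at that point involves only translations by $P'(F)$, so it consists of Whittaker coefficients. One of them is therefore nonzero. Since $H$ is adjoint, $T(F)$ permutes the generic characters of $[N_M]$ transitively, and the result follows.
\end{proof}

\section{The characters in the Fourier expansions}\label{sec:slice}
Let
\begin{align*}
\Sigma=\{x\in\mathfrak z(e):f+x\in\overline\OO\}.
\end{align*}
This is a closed subvariety, stable under $G_L\times G_R$. The statements of this section hold over any field containing $F$.

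\begin{lemma}\label{lem:rays}
Suppose that $0\ne x\in\Sigma$ and that the $(y,z)$-weights of $x$ lie on a line through the origin. Then this line passes through $(2,0)$, $(1,5)$ or $(1,-5)$. In particular $\Sigma\cap\mathfrak e_7=0$.
\end{lemma}
\begin{proof}
The element $f+x$ lies on the Slodowy slice at $f$ and differs from $f$. Its orbit therefore has dimension greater than $194$. The only such orbits in $\overline\OO$ are $A_4+A_2+A_1$ and $A_4+A_3$ \cite[Chapter~13]{Car85}. Indeed $(\ad f')^{10}=0$ by \eqref{eq:Mgrading}, and this identity fails on the other orbits of dimension $196$ or $198$, namely $A_5$, $D_5(a_1)+A_1$, $D_4+A_2$ and $E_6(a_3)$.

The weight spaces on the line form a proper Levi subalgebra containing $f+x$. By the Bala--Carter classification, a minimal Levi subalgebra containing $f+x$ has semisimple rank $7$ and one of the two types above. So our subalgebra has one of these types, and its dimension is $\dim L+2$ or $\dim L+6$. By \eqref{eq:table} this happens only for the three lines listed.
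\end{proof}

\begin{lemma}\label{lem:times}
Use the standard decomposition and let $t>0$.
\begin{enumerate}[leftmargin=*]
\item\label{it:z} On the path $(f,h,z)$, every $t\ne4/5$ is inert, and $\mathfrak x_t=0$ for $t<4/5$. The space $\mathfrak x_{4/5}$ is the standard $G_L$-module generated by $X$.
\item\label{it:y} On the path $(f,h,-y)$, every $t\ne1,4$ is inert, and $V_1=U_1^-N_L^-$. The nonzero points of $\Sigma\cap\mathfrak x_4$ are the $G_R$-conjugates of the nonzero multiples of $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
\eqref{it:z} A vector of $\mathfrak z(e)\cap[a,b,j]$ of $z$-weight $-k$ belongs to $\mathfrak x_t$ exactly when $t=(j+2)/k$. By \eqref{eq:decomp} this forces $t\ge1$ on $\mathfrak e_7$. On the three summands with $a=1$ it gives the values
\begin{align*}
4/5,\ 4/3,\ 4;\qquad6;\qquad8/3,\ 8,
\end{align*}
which are distinct. So any $x\in\mathfrak x_t$ has the form $x'+x''$, with $x'\in\mathfrak e_7$ and $x''$ in a single copy of the standard $G_L$-module.

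Let $x\in\Sigma$. After conjugation by $G_L$ we can assume that $x''$ has $y$-weight $1$. Contracting by $y$ gives $x'\in\Sigma$, hence $x'=0$. If $x''\neq0$, Lemma~\ref{lem:rays} now gives $k=5$.

\eqref{it:y} Here $\mathfrak x_t\ne0$ only for $t=1,4,6,8$. The value $1$ comes from $[2,0,0]$. For the other three, $\mathfrak x_t$ is the $G_R$-module of binary forms of degree $b=5,1,3$, on which $y$ acts by scalars. Suppose that $0\neq x\in\Sigma\cap\mathfrak x_t$ has a root of multiplicity $k\geq1$. The closure of its orbit under $G_R$ and the scalars contains a monomial of $z$-weight $\pm(b-2k)$. Lemma~\ref{lem:rays} gives $b=k=5$. Thus $x$ is a multiple of the fifth power of a linear form.
\end{proof}

We also need the decomposition $\mathfrak j=[e,\h]$, $\mathfrak k=\mathfrak z(f)$ in combination with $f'$. The form $(f,[\cdot,\cdot])$ is nondegenerate on $\mathfrak j$ and pairs $h$-weights with sum $2$, while $(X,[\cdot,\cdot])$ pairs $h$-weights with sum $-2$. By triangularity $(f',[\cdot,\cdot])$ is nondegenerate on $\mathfrak j$ as well. Equivalently,
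\begin{align}\label{eq:transversal}
\h=[\mathfrak j,f']\oplus\mathfrak z(e).
\end{align}

By \eqref{eq:decomp}, the part of $\mathfrak z(e)$ of $s^-$-weight $-2$ has a basis $X,x_1,\ldots,x_5$, where the $(y,z)$-weights of $x_1,\ldots,x_5$ are
\begin{align*}
(0,-2),\qquad(0,-4),\qquad(0,-6),\qquad(-1,-3),\qquad(-2,0).
\end{align*}
Since $\omega_5=-(5y+z)/2$, the $\omega_5$-weight of $x_k$ is $k$. The vectors $x_1$ and $x_5$ span the Lie algebras of $N_R^-$ and $N_L^-$. Normalize $x_1$ by $(x_1,E_R)=1$.

\begin{lemma}\label{lem:curve}
There are $c_1,\ldots,c_5\in F$, with $c_1=1$ and $c_5\ne0$, such that the points of $\overline\OO$ in the affine space $\mathcal A=f'+\langle x_1,\ldots,x_5\rangle$ are exactly
\begin{align*}
p(a)=f'+\sum_{k=1}^5c_ka^kx_k.
\end{align*}
Each $p(a)$ is conjugate to $f'$ by an element which centralizes $s^-$ and is defined over $F(a)$.
\end{lemma}
\begin{proof}
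Let $\h_j(k)$ be the space of $s^-$-weight $j$ and $\omega_5$-weight $k$. By \eqref{eq:transversal},
\begin{align}\label{eq:levelk}
\h_{-2}(k)=[\h_0(k),f']+\langle x_k\rangle,\qquad1\le k\le5.
\end{align}
The cokernel of $\ad f':\h_0(k)\to\h_{-2}(k)$ counts the copies of $[k-2]$ in the $k$-th module of \eqref{eq:Mgrading}, under $(e',h',f')$. It is zero for $k=1$. For $k=2,3,4,5$ these modules are
\begin{align*}
[4]\otimes([4]\oplus[0]),\qquad[4]\otimes[3],\qquad[6]\oplus[2],\qquad[3],
\end{align*}
and the cokernel is nonzero. Hence $x_k\in[\h,f']$ if and only if $k=1$.

Choose $\xi_1\in\h_0(1)$ with $[\xi_1,f']=x_1$, and conjugate $f'$ by $\exp\xi_1$. For $k=2,\ldots,5$ in turn, use \eqref{eq:levelk} to conjugate by an element of $\exp\h_0(k)$ which moves the component of $\omega_5$-weight $k$ into $\langle x_k\rangle$. The lower components are not affected. The result is a point $p(1)\in\mathcal A$ with $c_1=1$, and conjugation by $\omega_5(a)$ takes it to $p(a)$.

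The variety $\overline\OO$ is smooth at $f'$, with tangent space $[\h,f']$. So the tangent space of $\mathcal A\cap\overline\OO$ at $f'$ is $\langle x_1\rangle$, and near $f'$ this intersection is the curve $p(a)$. The cocharacter $\omega_5$ contracts $\mathcal A$ to $f'$ and preserves both the curve and the intersection. They are therefore equal.

Suppose that $c_5=0$. If $c_4\ne0$, contract $p(1)-f$ by the cocharacter $3y-z$. It has weight $0$ on $x_4$ and positive weights on $X,x_1,x_2,x_3$, so $c_4x_4\in\Sigma$. If $c_4=0$, contracting by $y$ gives $x_1+c_2x_2+c_3x_3\in\Sigma\cap\mathfrak e_7$. Both conclusions contradict Lemma~\ref{lem:rays}.
\end{proof}

We now scale $E_L$ so that $(c_5x_5,E_L)=1$. Then $N_LN_R<V^-$ and
\begin{align}\label{eq:fifth}
\psi_{p(a)}(n_L(b)n_R(b'))=\psi(a^5b+ab').
\end{align}

\section{The construction}\label{sec:global}
\subsection{The global integral}
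Let $U=\exp\h^h_{\ge2}$. The group $G_L\times G_R$ normalizes $U$ and fixes $\psi_f$. Define
\begin{align*}
K_\theta(g,g')=\theta^{U,f}(gg'),\qquad g\in\widetilde G_L(\A)=G^{(5)}(\A),\quad g'\in G_R(\A)=G(\A).
\end{align*}
This function is automorphic and of uniform moderate growth, and it is genuine in $g$. Hence the integrals \eqref{eq:lifts} converge absolutely and define automorphic functions of uniform moderate growth. Whenever their constant terms vanish they are rapidly decreasing, and belong to the cuspidal spectrum.

The local analog of the kernel is the representation $\Omega_\nu=J(U,f)$ of $G^{(5)}(F_\nu)\times G(F_\nu)$. The following theorem is proved in Section~\ref{sec:local}.

\begin{theorem}\label{thm:local}
Let $\pi_\nu$ and $\sigma_\nu$ be irreducible unramified representations such that $\pi_\nu\otimes\sigma_\nu$ is a quotient of $\Omega_\nu$. Then $\pi_\nu$ and $\sigma_\nu$ have the same Satake parameter.
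\end{theorem}

Let $\pi$ and $\sigma$ be irreducible and cuspidal, and suppose that
\begin{align}\label{eq:pairing}
\langle\theta(\varphi),\phi\rangle=\langle\theta(\phi),\varphi\rangle\ne0
\end{align}
for some $\theta\in\Theta$, $\varphi\in\pi$ and $\phi\in\sigma$. Then $\pi_\nu\otimes\sigma_\nu$ is a quotient of $\Omega_\nu$ for almost all $\nu$. By Theorem~\ref{thm:local}, $\sigma$ is a Shimura lift of $\pi$.

\subsection{Unfolding}\label{sec:unfold}
On the path $(f,h,z)$ put $U'=U^-_{4/5}$ and $V=V_{4/5}$. No vector has $(h+\frac45z)$-weight $1$, so
\begin{align*}
\mathfrak v=\mathfrak j^{h+\frac45z}_{>1}\oplus\mathfrak r,
\end{align*}
where $\mathfrak r$ is the two-dimensional part of $\mathfrak z(f)$ of $z$-weight $5$. The group $N_L$ fixes $f'$, and it is the stabilizer of $X$ in $G_L$. The group $N_R$ centralizes $\mathfrak r$. It changes $f'$ by elements of $\mathfrak z(e)$ of $z$-weight greater than $-5$, and these are orthogonal to $\mathfrak j\oplus\mathfrak r$. Thus $N_LN_R$ fixes the character $\psi_{f'}$ of $V$. For $a\in F$ define
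\begin{align*}
\mathcal W_a(\theta)(g)=\int\limits_{F\bs\A}\theta^{V,f'}(n_R(b)g)\psi^{-1}(ab)\,db.
\end{align*}

\begin{proposition}\label{prop:key}
For every $a\in F$, $\mathcal W_a$ does not vanish identically on $\Theta$, and
\begin{align*}
\mathcal W_a(\theta)(n_L(b)g)=\psi(a^5b)\mathcal W_a(\theta)(g),\qquad\forall b\in\A.
\end{align*}
Locally, the space of $N_R$-coinvariants of $J(V,f')$ is one-dimensional. The group $N_L$ acts on it trivially, and $\omega_5(c)^{[5]}$ acts by a positive scalar.
\end{proposition}
\begin{proof}
Consider the path $(f',h+\frac45z,y+\frac15z)$ for $0\le t\le1$, keeping $\mathfrak j=[e,\h]$ and $\mathfrak k=\mathfrak z(f)$. This is a path by \eqref{eq:transversal}, and because $y+\frac15z=-\frac25\omega_5$. We have $V_0=V$ and $s_1=s^-$.

The $s_t$-weights of $\mathfrak r$ are $2$ and $2+2t$. By \eqref{eq:decomp}, the other weights of $\mathfrak k$ are less than $2$ at $t=0$ and at most $2$ at $t=1$. So for $0<t<1$ we have $\mathfrak x_t=0$ and $\mathfrak u_t=\mathfrak j^{s_t}_{>1}\oplus\mathfrak r$. At the end of the path $V_1=V^-$ and $\mathfrak x_1=\langle x_1,\ldots,x_5\rangle$.

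The operators $\ad E_L$ and $\ad E_R$ preserve $\mathfrak j$ and $\mathfrak r$, and raise $s_t$-weights when $t>0$. As noted above, $N_LN_R$ fixes the restriction of $f'$ to $\mathfrak j\oplus\mathfrak r$. Hence Corollary~\ref{cor:inert} applies to $R=\omega_5(\mathbb G_m)N_LN_R$, and gives $(V,f')\sim_R(U_1^-,f')$. By Lemmas~\ref{lem:exchange}, \ref{lem:vanish} and \ref{lem:curve} and by \eqref{eq:fifth},
\begin{align*}
\theta^{U_1^-,f'}(n_L(b)n_R(b'))=\sum_{a\in F}\theta^{V^-,p(a)}(1)\,\psi(a^5b+ab').
\end{align*}
Thus the restriction of every $\theta^{V,f'}$ to $N_LN_R$ has an expansion of this shape. Applied to the right translates of $\theta$, this proves the equivariance. By Lemma~\ref{lem:curve} and Proposition~\ref{prop:top}, each coefficient $\theta^{V^-,p(a)}(1)$ is nonzero for some $\theta$. This proves the nonvanishing.

Locally, taking $N_R$-coinvariants of $J(U_1^-,f')$ restricts the sheaf on $\mathfrak x_1$ to the hyperplane where the coefficient of $x_1$ is zero. This hyperplane meets the support only at the point corresponding to $p(0)=f'$. We obtain $J(V^-,f')$, and Proposition~\ref{prop:top} applies again.
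\end{proof}

The group $G_L$ centralizes $h$, $z$ and $f$, and preserves $\mathfrak j$ and $\mathfrak k$. The same holds for $T_R$. The group $N_R$ fixes $f$, preserves $\mathfrak j$ and $\mathfrak k$, and raises weights along the path $(f,h,z)$. So Lemma~\ref{lem:times}\eqref{it:z} and Corollary~\ref{cor:inert} give
\begin{align}\label{eq:two}
(U,f)\sim_R(U',f),\qquad(V,f)\sim_R(U_\infty,f),\qquad R=G_L\times B_R.
\end{align}
Here $U_\infty$ denotes $U_t$ for large $t$. It is the product of a maximal unipotent subgroup of $L$ and the unipotent radical of the parabolic subgroup $P_z$ defined by $z$.

We say that $\theta$ and $\theta_1$ \emph{match} if $\theta^{U,f}=\theta_1^{U',f}$ on $\widetilde G_L(\A)\times N_R(\A)$. By \eqref{eq:two} every $\theta$ matches some $\theta_1$, and every $\theta_1$ is matched by some $\theta$.

\begin{proposition}\label{prop:unfold}
If $\theta$ and $\theta_1$ match and $\varphi$ is a genuine cusp form, then for all $a\in F$,
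\begin{align}\label{eq:unfold}
W_a(\theta(\varphi))(1)=\int\limits_{N_L(\A)\bs G_L(\A)}\mathcal W_a(\theta_1)(g)\,\overline{W_{a^5}(\varphi)(g)}\,dg,
\end{align}
and the integral converges absolutely.
\end{proposition}
\begin{proof}
The group $G_L(F)$ has two orbits on $\mathfrak x_{4/5}(F)$. Therefore
\begin{align}\label{eq:twoorbits}
\theta_1^{U',f}(r)=\theta_1^{V,f}(r)+\sum_{\gamma\in N_L(F)\bs G_L(F)}\theta_1^{V,f'}(\gamma r).
\end{align}

We claim that the first term is orthogonal to $\varphi$. By \eqref{eq:two} it suffices to show this for the constant term of any element of $\Theta$ along $P_z$. The Levi part of $P_z$ contains $G_L$ as a normal subgroup. The constant term of the Borel Eisenstein series along $P_z$ is a finite sum of Borel Eisenstein series of this Levi part. In its domain of convergence, each of these restricts on $\widetilde G_L(\A)$ to an Eisenstein series, and is orthogonal to $\varphi$. The claim follows by meromorphic continuation and passage to residues.

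The sum in \eqref{eq:twoorbits} is part of the Fourier series of a smooth function on $(F\bs\A)^2$. The sum of its absolute values is bounded in terms of finitely many derivatives of $\theta_1$, so it has moderate growth on a Siegel set. We may therefore unfold it against $\overline\varphi$. Taking the $a$-th coefficient along $N_R$ gives
\begin{align*}
\int\limits_{N_L(F)\bs G_L(\A)}\mathcal W_a(\theta_1)(g)\overline{\varphi(g)}\,dg.
\end{align*}
By Proposition~\ref{prop:key} this is the right hand side of \eqref{eq:unfold}.
\end{proof}

Since $N_R$ centralizes $\mathfrak r$, we also have
\begin{align}\label{eq:multiplier}
\mathcal W_a(\theta_1)(g\exp Z)=\psi((\Ad(g)^{-1}X,Z))\,\mathcal W_a(\theta_1)(g),\qquad g\in\widetilde G_L(\A),\ Z\in\mathfrak r(\A).
\end{align}

\begin{theorem}\label{thm:lift}
Let $\pi$ be a genuine irreducible cuspidal representation of $G^{(5)}(\A)$. The functions $\theta(\varphi)$, for $\theta\in\Theta$ and $\varphi\in\pi$, are cuspidal and span a nonzero $G(\A)$-invariant space. Each irreducible summand of its closure is a Shimura lift of $\pi$. The coefficient $W_a$ is nonzero on this space if and only if $W_{a^5}$ is nonzero on $\pi$.
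\end{theorem}
\begin{proof}
The space is invariant because $\Theta$ is. If $W_{a^5}$ vanishes on $\pi$, then $W_a$ vanishes on the lift, by \eqref{eq:unfold}. The case $a=0$ gives cuspidality.

Conversely, suppose that \eqref{eq:unfold} vanishes for all data. Push the integrand forward by the continuous injection $g\mapsto\Ad(g)^{-1}X$ of $N_L(\A)\bs G_L(\A)$ into $\A^2$. The result is a finite measure. By \eqref{eq:multiplier}, the values of its Fourier transform are the integrals \eqref{eq:unfold} for translates of $\theta_1$. So the measure is zero, and the integrand vanishes identically. Evaluating at $g=1$ and using Proposition~\ref{prop:key}, we find that $W_{a^5}$ vanishes on $\pi$.

Since $\pi$ is cuspidal, $W_a$ is nonzero on it for some $a\in F^*$. Then so is $W_{a^5}$, because $a^4$ is a square. Hence the lift is nonzero. Each summand $\sigma$ satisfies \eqref{eq:pairing}, and is therefore a Shimura lift of $\pi$.
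\end{proof}

\subsection{The lift in the opposite direction}
\begin{proposition}\label{prop:cusp}
For every cusp form $\phi$ on $G(\A)$, the function $\theta(\phi)$ is cuspidal.
\end{proposition}
\begin{proof}
We compute the constant term along $N_L^-$, using the path $(f,h,-y)$ and Lemma~\ref{lem:times}\eqref{it:y}. Apply Corollary~\ref{cor:inert} on $(0,1)$ with $R=N_L^-\times G_R$, then on $(1,4)$ with $R=G_R$. It shows that the functions $g'\mapsto\int_{[N_L^-]}K_\theta(n,g')\,dn$ are the restrictions to $G_R(\A)$ of the coefficients along $(U_4^-,f)$. We have $V_4=V^+$, and
\begin{align}\label{eq:backexp}
\theta^{U_4^-,f}(g')=\theta^{V^+,f}(g')+\sum_{\gamma\in(T_RN_R^-)(F)\bs G_R(F)}\ \sum_{c\in F^*}\theta^{V^+,f+cX}(\gamma g').
\end{align}
We show that both terms are orthogonal to $\phi$.

Continuing along the path gives $(V^+,f)\sim_{G_R}(U_{100},f)$. Now switch to the path $(f,h-100y,z)$, $0\le t\le1$, with the same decomposition. It starts at the group $U_{100}$. On this path $\mathfrak x_t\subset\mathfrak e_7$, so every $t$ is inert by Lemma~\ref{lem:rays}. Its final group $V_1$ contains $N_R$, on which $\psi_f$ is trivial. Corollary~\ref{cor:inert} with $R=N_R$, applied to all translates of $\theta$, shows that the first term of \eqref{eq:backexp} is left invariant under $N_R(\A)$. As it is also automorphic, it is constant.

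Next, $\omega_5(\mathbb G_m)\ltimes N_R^-$ centralizes $s^+$ and $f'$. Its preimage acts on $J(V^+,f')$, which is one-dimensional by Proposition~\ref{prop:top}. The subgroup $N_R^-(F_\nu)$ consists of commutators, so it acts trivially. Since $F+F_\nu$ is dense in $\A$, every $\theta^{V^+,f'}$ is left invariant under $N_R^-(\A)$. Conjugating by $y(c)$ gives the same for $f+cX$. Now unfold the second term of \eqref{eq:backexp} against $\overline\phi$, which is justified as in Proposition~\ref{prop:unfold}. The inner integral is the constant term of $\phi$, hence zero.
\end{proof}

\subsection{Periods and Fourier coefficients}\label{sec:periods}
For $l\in F^*$ define
\begin{align*}
P_l(\theta,\phi)=\int\limits_{[G]}\ \int\limits_{F\bs\A}K_\theta(n(b),g')\psi^{-1}(lb)\,db\ \overline{\phi(g')}\,dg'=W_l(\theta(\phi))(1).
\end{align*}

\begin{theorem}\label{thm:back}
The functions $\theta(\phi)$ span a dense subspace of the genuine cuspidal spectrum of $G^{(5)}(\A)$. For an irreducible cuspidal representation $\sigma$ of $G(\A)$, the following are equivalent.
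\begin{enumerate}[leftmargin=*]
\item\label{it:a} $\sigma$ is a Shimura lift of a genuine irreducible cuspidal representation.
\item\label{it:b} $\theta(\phi)\ne0$ for some $\theta\in\Theta$ and $\phi\in\sigma$.
\item\label{it:c} $P_l(\theta,\phi)\ne0$ for some $l\in F^*$, $\theta\in\Theta$ and $\phi\in\sigma$.
\end{enumerate}
\end{theorem}
\begin{proof}
The orthogonal complement of the span is invariant. An irreducible summand of it would have zero lift, which contradicts Theorem~\ref{thm:lift}. This proves density. Proposition~\ref{prop:cusp} shows that \eqref{it:b} and \eqref{it:c} are equivalent. Together with \eqref{eq:pairing} it shows that \eqref{it:b} implies \eqref{it:a}.

Assume \eqref{it:a}. By Theorem~\ref{thm:lift}, \eqref{it:b} holds for some $\sigma'$ with the same Satake parameters as $\sigma$ almost everywhere. Cuspidal representations of $\GL_2$ with the same adjoint lift differ by a twist, and multiplicity one holds for $\SL_2$ \cite[Theorems~4.1.1, 4.1.2]{Ram00}. Each of $\sigma$ and $\sigma'$ is generic for some character, and a packet has only one member which is generic for a given character. Hence $\sigma$ is the conjugate of $\sigma'$ by $\diag(d,1)$ for some $d\in F^*$.

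Now $\lambda=(y+z)/2=2\omega_8-\omega_5$ belongs to $Y$. The element $\lambda(d)\in H(F)$ fixes $(U,\psi_f)$ and acts on both copies of $G$ as conjugation by $\diag(d,1)$. So the space of kernels is stable under this conjugation, and \eqref{it:b} holds for $\sigma$.
\end{proof}

Fix a family of Satake parameters at almost all places. Let $\widetilde\Pi$ and $\Pi$ be the closed sums of the cuspidal representations with these parameters, on $G^{(5)}(\A)$ and on $G(\A)$. We choose orthonormal bases of these spaces which are adapted to irreducible summands, to archimedean types and to levels.

\begin{theorem}\label{thm:KZ}
Let $S$ be a sufficiently large finite set of places, and let $\Phi$ be a genuine smooth compactly supported function on $G^{(5)}(F_S)$. There is $\theta\in\Theta$ such that for every pair $(\widetilde\Pi,\Pi)$ and every $l\in F^*$,
\begin{align}\label{eq:KZ}
\sum_{\varphi}W_l(\varphi)(1)\int\limits_{G(F_S)}\Phi(g)\overline{W_1(\varphi)(g)}\,dg=\sum_{\phi}P_l(\theta,\phi)\,W_1(\phi)(1).
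\end{align}
Here $\varphi$ runs over the basis vectors of $\widetilde\Pi$ which are unramified outside $S$, and $\phi$ over the basis of $\Pi$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:key}, $\mathcal W_1(\theta_0)(1)\ne0$ for some $\theta_0$. Take $S$ so large that $\theta_0$, $\psi$, the embedding and the pairing between $\mathfrak r$ and $\mathfrak x_{4/5}$ are unramified outside $S$.

The map $g\mapsto\Ad(g)^{-1}X$ identifies $N_L(F_S)\bs G_L(F_S)$ with an open subset of $F_S^2$. By \eqref{eq:multiplier}, convolution along $\mathfrak r(F_S)$ multiplies $\mathcal W_1(\theta_0)$ by any given test function on this set. Using translates of $\theta_0$ and a partition of unity, we find $\theta_1$, unramified outside $S$, such that
\begin{align*}
\mathcal W_1(\theta_1)(g)=\int\limits_{F_S}\Phi(n(b)g)\psi^{-1}(b)\,db,\qquad g\in G^{(5)}(F_S).
\end{align*}
Let $\theta$ match $\theta_1$. For $a=1$, the integral \eqref{eq:unfold} depends only on the projection of $\varphi$ to the vectors which are unramified outside $S$. Let $\varphi$ be such a vector, and apply the Iwasawa decomposition at $\nu\notin S$, with torus part $y(c)$. By \eqref{eq:multiplier}, $\mathcal W_1(\theta_1)$ vanishes unless $|c|\ge1$. On the other hand $W_1(\varphi)$ vanishes unless $|c|\le1$. Thus, with the usual unramified measures,
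\begin{align}\label{eq:Spart}
W_1(\theta(\varphi))(1)=\int\limits_{G(F_S)}\Phi(g)\overline{W_1(\varphi)(g)}\,dg.
\end{align}

Since $K_\theta$ has uniform moderate growth, its component
\begin{align*}
\sum_{\varphi,\phi}\langle K_\theta,\varphi\otimes\phi\rangle\,\varphi\otimes\phi
\end{align*}
in $\widetilde\Pi\,\widehat\otimes\,\Pi$ converges absolutely and locally uniformly. By Theorem~\ref{thm:lift} we have $\theta(\varphi)\in\Pi$. By Proposition~\ref{prop:cusp} and \eqref{eq:pairing} we have $\theta(\phi)\in\widetilde\Pi$. So this component equals both $\sum_\varphi\varphi\otimes\theta(\varphi)$ and $\sum_\phi\theta(\phi)\otimes\phi$. Apply $W_l\otimes W_1$ to both expressions and use \eqref{eq:Spart}.
\end{proof}

\section{Computation of the correspondence with unramified data}\label{sec:local}
In this section we prove Theorem~\ref{thm:local}. We omit $\nu$, and identify $T_R$ with $F^*$ by means of $z$.

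\subsection{The Jacquet module of $\Omega$}
By \eqref{eq:two}, $\Omega$ is $J(U',f)$ up to a positive character of $T_R$. Lemma~\ref{lem:exchange}\eqref{it:expand} describes this module by a sheaf on $\mathfrak x_{4/5}$. The group $G_L\times T_R$ has two orbits on this space, and $N_R$ acts fiberwise. Taking $N_R$-coinvariants gives an exact sequence of $\widetilde G_L\times T_R$-modules
\begin{align}\label{eq:exact}
0\longrightarrow A\longrightarrow\Omega_{N_R}\longrightarrow B\longrightarrow0,
\end{align}
where $A$ comes from the open orbit and $B$ from the origin.

\begin{lemma}\label{lem:B}
The element $z(c^5)$ acts on $B$ by $|c^5|^2$.
\end{lemma}
\begin{proof}
The character $\delta_{\mathfrak u}$ is trivial on $T_R$. By Corollary~\ref{cor:inert},
\begin{align*}
B\cong J(U_\infty,f)\otimes\delta_{\mathfrak u_\infty\cap\mathfrak j}^{-1/2}
=\big(J(U_\infty,f)\otimes\delta_{\mathfrak u_\infty}^{-1/2}\big)\otimes\delta_{\mathfrak u_\infty\cap\mathfrak k}^{1/2}.
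\end{align*}
The sum of the positive $z$-weights on $\mathfrak k$ can be read off from the summands of \eqref{eq:decomp}, taken in order:
\begin{align*}
18+2+8+2+6+2+12+6+2=58.
\end{align*}
The corresponding sum on $\h$ is
\begin{align*}
54+10+56+2+18+10+60+42+18=270.
\end{align*}
The image of $z(c^5)$ in the cover is $z(c)^{[5]}$. By \ref{E1} it acts on the normalized Jacquet module along $P_z$ by $|c^5|^{-135/5}$. The total exponent is $29-27=2$.
\end{proof}

The stabilizer of $X$ in $G_L\times T_R$ is
\begin{align*}
R_0=N_L\rtimes\{y(c^5)z(c):c\in F^*\},\qquad y(c^5)z(c)=\omega_5(c)^{-2}.
\end{align*}
By Proposition~\ref{prop:key}, $A=\ind_{\widetilde R_0}^{\widetilde G_L\times T_R}\chi$ (unnormalized compact induction), for a genuine character $\chi$ which is trivial on $N_L$. Define a quasi-character $\chi_0$ of $F^*$ by
\begin{align*}
\chi(y(c)^{[5]}z(c))=|c|^6\chi_0(c).
\end{align*}
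By the same proposition, $\chi_0^5$ is positive.

Let $\eta$ be a quasi-character of $F^*$. Integration over $T_R$ identifies the largest quotient of $A$ on which $T_R$ acts by $\eta|\cdot|$. It is the space of smooth genuine functions on $N_L\bs\widetilde G_L$ which transform on the left under $y(c)^{[5]}$ by $|c|^5\chi_0\eta^{-1}(c)$. This space is zero unless $\chi_0\eta^{-1}$ is trivial on $\mu_5$, and in that case it is a sum of copies of $\widetilde I(\chi_0\eta^{-1})$.

\subsection{Concluding the computation}
Assume $|\eta|\ne|\cdot|$. By Lemma~\ref{lem:B}, the operator $z(\varpi^5)-|\varpi|^{10}$ maps $\Omega_{N_R}$ into $A$, and it acts invertibly on the character $\eta|\cdot|$. So in \eqref{eq:exact} the modules $A$ and $\Omega_{N_R}$ have the same $\eta|\cdot|$-coinvariants. By Frobenius reciprocity, for any genuine irreducible $\pi$,
\begin{align}\label{eq:criterion}
\Hom(\Omega,\pi\otimes I(\eta))\ne0\quad\Longleftrightarrow\quad
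\chi_0\eta^{-1}|_{\mu_5}=1\ \text{ and $\pi$ is a quotient of }\widetilde I(\chi_0\eta^{-1}).
\end{align}

\begin{lemma}\label{lem:chi0}
We have $\chi_0=1$.
\end{lemma}
\begin{proof}
Take an unramified $\mu$ in general position and put $\eta=\chi_0\mu^{-1}$. By \eqref{eq:criterion} there is a nonzero map $\Omega\to\widetilde I(\mu)\otimes I(\eta)$. Since $I(\eta)\cong I(\eta^{-1})$, we can apply \eqref{eq:criterion} again with $\eta^{-1}$. This shows that $\widetilde I(\mu)$ is a quotient of $\widetilde I(\chi_0^2\mu^{-1})$. Hence $\chi_0^2\mu^{-1}=\mu^{\pm1}$, and in general position this forces $\chi_0^2=1$. Then $\chi_0=\chi_0^5$ is positive and has finite order, so it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The unramified representation $\sigma$ embeds in $I(\eta)$ for an unramified $\eta$ with $|\eta(\varpi)|\ge1$. In particular $|\eta|\ne|\cdot|$. By \eqref{eq:criterion} and Lemma~\ref{lem:chi0}, $\pi$ is a quotient of $\widetilde I(\eta^{-1})$. The Satake parameters attached to $\eta$ and $\eta^{-1}$ are conjugate in $\SO_3(\C)$.
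\end{proof}

\appendix
\section{List of common notation and definitions}
\begin{itemize}[leftmargin=*]
\item $f$, $f'=f+X$: nilpotent elements of types $A_4+A_2$ and $A_4+A_3$, with $\OO$ the orbit of $f'$; \S~\ref{sec:embedding}.
\item $G_L$, $G_R$: the covered and the linear copy of $\SL_2$, with coroots $y$ and $z$; \S~\ref{sec:embedding}.
\item $\theta^{U,p}$, $J(U,p)$: a Fourier coefficient and its local analog; \S~\ref{sec:paths}.
\item $U_t^\pm$, $V_t$, $\mathfrak x_t$, $\sim_R$: the objects attached to a path; \S~\ref{sec:paths}.
\item $p(a)$: the curve relating the frequencies $a$ and $a^5$; Lemma~\ref{lem:curve}.
\item $K_\theta$, $\Omega_\nu$, $\mathcal W_a$, $P_l$: the kernel, its local analog, the unfolded coefficient and the period; \S~\ref{sec:global}.
\end{itemize}

\begin{thebibliography}{FJLS17}
\bibitem[BBF$^+$23]{BBF23} G.~Bellamy, C.~Bonnaf\'e, B.~Fu, D.~Juteau, P.~Levy and E.~Sommers, \emph{A new family of isolated symplectic singularities with trivial local fundamental group}, Proc. Lond. Math. Soc. 126 (2023).
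\bibitem[BZ76]{BZ76} I.~N. Bernstein and A.~V. Zelevinsky, \emph{Representations of the group $GL(n,F)$ where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).
\bibitem[BD01]{BD} J.-L. Brylinski and P.~Deligne, \emph{Central extensions of reductive groups by $K_2$}, Publ. Math. IHES 94 (2001).
\bibitem[Car85]{Car85} R.~W. Carter, \emph{Finite groups of Lie type: conjugacy classes and complex characters}, Wiley, 1985.
\bibitem[DM78]{DM78} J.~Dixmier and P.~Malliavin, \emph{Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables}, Bull. Sci. Math. 102 (1978).
\bibitem[Fli80]{Fli80} Y.~Z. Flicker, \emph{Automorphic forms on covering groups of $GL(2)$}, Invent. Math. 57 (1980).
\bibitem[FG20]{FG20} S.~Friedberg and D.~Ginzburg, \emph{Classical theta lifts for higher metaplectic covering groups}, Geom. Funct. Anal. 30 (2020).
\bibitem[FJLS17]{FJLS17} B.~Fu, D.~Juteau, P.~Levy and E.~Sommers, \emph{Generic singularities of nilpotent orbit closures}, Adv. Math. 305 (2017).
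\bibitem[Gao17]{Gao17} F.~Gao, \emph{Distinguished theta representations for certain covering groups}, Pacific J. Math. 290 (2017); arXiv:1602.01880.
\bibitem[Gao18]{Gao18} F.~Gao, \emph{The Langlands--Shahidi $L$-functions for Brylinski--Deligne extensions}, Amer. J. Math. 140 (2018).
\bibitem[GLT25]{GLT25} F.~Gao, B.~Liu and W.-Y. Tsai, \emph{Quasi-admissible, raisable nilpotent orbits, and theta representations}, Sci. China Math. 68 (2025).
\bibitem[GRS97]{GRS97} D.~Ginzburg, S.~Rallis and D.~Soudry, \emph{Cubic correspondences arising from $G_2$}, Amer. J. Math. 119 (1997).
\bibitem[GRS11]{GRS11} D.~Ginzburg, S.~Rallis and D.~Soudry, \emph{The descent map from automorphic representations of $GL(n)$ to classical groups}, World Scientific, 2011.
\bibitem[GGS17]{GGS17} R.~Gomez, D.~Gourevitch and S.~Sahi, \emph{Generalized and degenerate Whittaker models}, Compos. Math. 153 (2017).
\bibitem[GGS21]{GGS21} R.~Gomez, D.~Gourevitch and S.~Sahi, \emph{Whittaker supports for representations of reductive groups}, Ann. Inst. Fourier 71 (2021).
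\bibitem[Kap19]{Kap19} E.~Kaplan, \emph{Doubling constructions and tensor product $L$-functions: coverings of the symplectic group}, arXiv preprint, 2019.
\bibitem[KOW24]{KOW24} E.~Karasiewicz, E.~Okada and R.~Wang, \emph{The stable wave front set of theta representations}, arXiv:2411.02073.
\bibitem[KP84]{KP84} D.~A. Kazhdan and S.~J. Patterson, \emph{Metaplectic forms}, Publ. Math. IHES 59 (1984).
\bibitem[Koh85]{Koh85} W.~Kohnen, \emph{Fourier coefficients of modular forms of half-integral weight}, Math. Ann. 271 (1985).
\bibitem[KZ81]{KZ81} W.~Kohnen and D.~Zagier, \emph{Values of $L$-series of modular forms at the center of the critical strip}, Invent. Math. 64 (1981).
\bibitem[Les19]{Les19} S.~Leslie, \emph{A generalized theta lifting, CAP representations, and Arthur parameters}, Trans. Amer. Math. Soc. 372 (2019).
\bibitem[Liu26]{Liu26} T.~Liu, \emph{A new way integral for the $n$-fold cover of $SL_2$}, arXiv:2610.19110.
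\bibitem[MR99]{MR99} Z.~Mao and S.~Rallis, \emph{On a cubic lifting}, Israel J. Math. 112 (1999).
\bibitem[MW87]{MW87} C.~M{\oe}glin and J.-L. Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. 196 (1987).
\bibitem[MW95]{MW95} C.~M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.
\bibitem[Niw75]{Niw75} S.~Niwa, \emph{Modular forms of half integral weight and the integral of certain theta-functions}, Nagoya Math. J. 56 (1975).
\bibitem[Pat15]{Pat15} S.~P. Patel, \emph{A theorem of M{\oe}glin and Waldspurger for covering groups}, Pacific J. Math. 273 (2015).
\bibitem[Ram00]{Ram00} D.~Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $SL(2)$}, Ann. of Math. 152 (2000).
\bibitem[Shi73]{Shi73} G.~Shimura, \emph{On modular forms of half integral weight}, Ann. of Math. 97 (1973).
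\bibitem[Shn75]{Shn75} T.~Shintani, \emph{On construction of holomorphic cusp forms of half integral weight}, Nagoya Math. J. 58 (1975).
\bibitem[Wal80]{Wal80} J.-L. Waldspurger, \emph{Correspondance de Shimura}, J. Math. Pures Appl. 59 (1980).
\end{thebibliography}

\end{document}
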